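# Adversarially Robust Cut Sparsification via Slowly Changing Residuals

Claude

*Autonomous unpublished manuscript*

## Abstract

In a dynamic graph stream, edges are inserted and deleted, and an algorithm must describe the current graph without storing it. In 2012, Ahn, Guha, and McGregor showed that $\tilde O(n/\varepsilon^2)$ bits suffice to approximate every cut within $1\pm\varepsilon$ when the stream is fixed in advance. Against an adversary who sees the outputs, small-space sparsifiers were known only for streams without deletions. In this work, we first split an adaptive stream into logarithmically many residual graphs that change slowly, and in which every cut is concentrated on few vertices. We then learn each residual through private tests that charge only those vertices. The result is an adversarially robust algorithm that outputs a cut sparsifier after every update of a polynomial-length stream using $\tilde O(n/\varepsilon^2)$ bits. This is optimal up to polylogarithmic factors.

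## 1 Introduction

A network often changes because of what has been learned about it. An operator who is shown a bottleneck adds links across it, and an attacker removes them. An algorithm that monitors the network therefore receives inputs that depend on its own outputs, and through them on its random bits. The standard analyses of graph sketches exclude this dependence.

**Dynamic graph streams.** Let $V=[n]$ and let $E$ be the set of all unordered pairs of vertices. A dynamic stream of length $m$ defines graphs $x_0=0,x_1,\dots,x_m\in\{0,1\}^E$. The $t$-th update inserts an absent edge or deletes a present edge $e_t$. We write $\partial S$ for the set of pairs with exactly one endpoint in $S$, and $y(\partial S)=\sum_{e\in\partial S}y(e)$.

**Definition 1.1 (Cut sparsifier).** A weighted graph $H\in\mathbb R_{\ge0}^E$ is an *$\varepsilon$-sparsifier* of $x$ if $|H(\partial S)-x(\partial S)|\le\varepsilon\,x(\partial S)$ for every $S\subseteq V$.

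Sparsifiers were introduced in [BK96]. On a stream fixed in advance, they can be computed in $\tilde O(n/\varepsilon^2)$ bits [AGM12, GKP12]. The same bound holds for spectral sparsifiers [KLM+17] and for arbitrary weight updates [LMW26]. For $\varepsilon>1/\sqrt n$, any summary of all cuts needs $\Omega(n/\varepsilon^2)$ bits [ACK+16].

**The adversarial model.** In the model of [BJWY22], a computationally unbounded adversary produces the stream. Round $t$ has two steps:

1. The adversary, knowing $H_1,\dots,H_{t-1}$, chooses the $t$-th update.
2. The algorithm processes it, possibly drawing new random bits, and publishes $H_t$.

The algorithm succeeds if all $m$ outputs are correct. Any random bits that it keeps count toward its space.

**Deletions and flip number.** Generic transformations make an estimator robust at a cost of the *flip number* [BJWY22], or of its square root [HKM+20]. The flip number counts the significant changes of the estimated quantity, and with deletions it can be $\Omega(m)$. For frequency moments, the dense-sparse tradeoff of [BEO22] lowered this cost. Woodruff and Zhou [WZ24] lowered it further by removing the heavy hitters and paying only for the flips of the residual. Recent work achieves polylogarithmic space for $F_p$ with $p\le2$ [GLW+26a, GLW+26b], and the optimal dependence on $\varepsilon$ for $F_2$ [GLL+26].

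These results do not give sparsifiers, which must preserve exponentially many quantities of very different sizes. For graphs, robust sparsifiers are known on insertion-only streams [BHM+21, KS25, CWXZ25]. Dynamic data structures such as [BBP+22] tolerate adaptive deletions but store the whole graph. For adaptive streams of arbitrary polynomial length, we know of no earlier algorithm with $o(n^2)$ bits, even for a $(1+\varepsilon)$-approximation of the minimum cut. This leaves the following question:

> Can all cuts be approximated in near-linear space when edges are inserted and deleted adaptively?

### 1.1 Our Contributions

We show that they can, and that robustness costs only polylogarithmic factors in space.

**Theorem 1.2.** *Let $\varepsilon,\delta\in(0,1/2]$. There is an algorithm that, on any adaptive dynamic stream of length $m$, with probability at least $1-\delta$ outputs an $\varepsilon$-sparsifier with $O(n/\varepsilon^2)$ edges after every update. It uses $\frac{n}{\varepsilon^2}\operatorname{polylog}\frac{nm}{\varepsilon\delta}$ bits of space, including its stored randomness and working memory.*

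The theorem needs no random oracle and no cryptographic assumption. In the same space, it gives $(1+\varepsilon)$-approximate minimum, $s$–$t$ minimum, maximum, and sparsest cuts at all times. It extends to integer weights up to $W$, if each edge is inserted and deleted with its full weight, by running one copy for each of the $O(\log W)$ bits.

**Scope.** Our sparsifier need not be a subgraph of the input, and this is unavoidable. An adversary who keeps deleting reported edges would otherwise read the entire graph out of the algorithm's memory, which forces $\Omega(n^2)$ bits. This was observed for spanning forests in [CGS22]. Our result concerns space only, and the running time is exponential. We do not obtain spectral sparsifiers or handle arbitrary increments to edge weights.

### 1.2 Technical Overview

Our approach resembles the idea of [WZ24]: isolate the few coordinates responsible for rapid change, and spend differential privacy on a residual that flips rarely. They also stress that an error that is acceptable now can be ruinous after the input shrinks.

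For graphs, this difficulty appears at once. We can write $x_t$ as a sum of $O(\log m)$ differences over dyadic time intervals and sketch each with its own randomness. Each difference is decoded once, so adaptivity is harmless. However, its error is proportional to the cuts of *old* graphs. The adversary can then make any one of exponentially many cuts much smaller.

**Slowly changing residuals.** We replace each old graph by a *reference graph*, some of whose entries are occasionally reset to their current values. For each density $\phi$, we keep a partition of $V$ and refine it whenever a current cut crosses it too sparsely. Newly separated pairs are reset. This has two consequences:

- Only $\tilde O(n\phi)$ edges are ever recorded at density $\phi$.
- Inside the parts, a cut of size $k$ is determined by at most $k/\phi$ vertices. These play the role of heavy hitters.

The *residuals* are the differences between consecutive reference graphs. Each can be sampled using randomness drawn at the start of its own time interval.

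**Residual estimation.** We keep a hypothesis for each residual and test it privately against the sample. A mistake on a cut of size $k$ uses up about $\varepsilon^2k$ of a potential that starts at $\tilde O(n\phi)$. It takes about $k/\phi$ words to record, and it leaks information about the samples of only $k/\phi$ vertices. Thus all mistakes fit in $\tilde O(n/\varepsilon^2)$ bits, and an average vertex sees only $\tilde O(1/\varepsilon^2)$ flips. To get this bound for every vertex, we raise a vertex's weight in the partitioning rule whenever it is involved in a mistake.

**Earlier ideas that we use.** Learning from privately detected mistakes goes back to [HR10]. Combining a learner with a tree of fresh sketches is due to [GLW+26a]. Charging privacy only to the participants in positive tests is due to [KMS21, CL23], and was applied to sketches in [CLN+22, CSS25]. Our partitions use the charging argument of expander decompositions [KVV04], with vertex weights in the spirit of [GRST21].

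With a single sample, our analysis would give $\tilde O(n/\varepsilon^3)$ bits. We save the last factor of $1/\varepsilon$ by adapting the reference weights and the hierarchy of samples of [GLL+26]. The new ingredient is the decomposition into residuals, together with the weighting that makes both memory and privacy costs local.

### 1.3 Preliminaries

Let $L=\lceil\log_2\frac{nm}{\varepsilon\delta}\rceil$, and let $\tilde O$ hide powers of $L$. By decreasing $\varepsilon$ and $\delta$, we assume that $1/\varepsilon$ is an integer and that $L$ exceeds a sufficiently large absolute constant. Products and absolute values of vectors are entrywise, and $\triangle$ is symmetric difference.

**Theorem 1.3 ([BSS12]).** *Every graph has an $\varepsilon$-sparsifier that is a reweighted subgraph with $O(n/\varepsilon^2)$ edges.*

**Theorem 1.4 (Hierarchical decomposition [Räc02]; see also [RST14]).** *There are $d=O(\log n)$ and $\rho=O(\log^4n)$ such that every connected weighted graph $c$ has a laminar family $\mathcal C$ of nonempty proper vertex sets with the following properties. Each vertex lies in at most $d$ members. For every $S\subseteq V$, some $\mathcal F\subseteq\mathcal C$ has symmetric difference $S$ or $V\setminus S$ and satisfies $\sum_{C\in\mathcal F}c(\partial C)\le\rho\,c(\partial S)$.*

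In the usual formulation, $\mathcal C$ is a tree of height $d$ whose edge above $C$ has capacity $c(\partial C)$. The family $\mathcal F$ is a minimum tree cut separating $S$ from $V\setminus S$. Note that $|\mathcal C|\le2n$.

We also use the incidence sketch of [AGM12] with deterministic sparse recovery.

**Lemma 1.5.** *For every $N$ there is a deterministic linear sketch of $y\in\{-1,0,1\}^E$, using $O(nN\log n)$ bits, that recovers $y\mathbf 1_{\partial U}$ for every $U$ for which this vector has at most $N$ nonzero entries.*

*Proof.* Assign distinct Vandermonde vectors $\mathbf a_e$ of length $2N$ to the pairs, over a prime field of size in $(n^2,2n^2]$. Vertex $v$ stores $\sum_w\operatorname{sign}(w-v)\,y(vw)\,\mathbf a_{vw}$. Summing over $v\in U$ cancels the pairs inside $U$. Any $2N$ of the vectors are independent, so the sum determines the remaining entries. ∎

We fix the parameters
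$$\Lambda=L^3,\quad A=10\Lambda,\quad\theta=\frac{\varepsilon}{L^{10}},\quad\eta=\frac{\theta}{4dA},\quad J=\Big\lceil\log_2\frac A\theta\Big\rceil,\quad\Gamma=\frac{L^4}{\eta\theta},\quad\gamma=\frac1{L^3\Gamma}.$$
Thus $J=O(L)$, while $4^J$, $\Gamma$ and $1/\gamma$ are $\tilde O(\varepsilon^{-2})$. A *scale* is an integer $i$ with $-\log_2(2n)\le i\le\lceil\log_2(4n^2)\rceil$.

## 2 Adversarially Robust Threshold Tests

In this section, we show that a sample of pairs supports very many adaptive tests, provided that each vertex takes part in few tests that fire.

A *sampler* has parameters $\alpha\in(0,1/2]$ and $R\ge L^2$, with $R,1/\alpha\le2^{O(L)}$. Set
$$\lambda=L^2,\qquad M=2A+\lambda,\qquad K=\Big\lceil\frac{dM\lambda^4}{\theta}\Big(\frac{\sqrt R}{\alpha}+\frac A\theta\Big)\Big\rceil .$$
For each scale $i$, vertex $v$ and $r\in[K]$, the sampler independently draws a $\lambda$-wise independent function $h_{i,v,r}:V\to\{0,1\}$ with mean $p_i=\min(1,2^{-i})$. Each has a seed of at most $\lambda^2$ bits. A pair $vw$ is *sampled at scale $i$* if $h_{i,v,r}(w)=1$ or $h_{i,w,r}(v)=1$ for some $r$.

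**Definition 2.1 (Tests).** A *probe* is a set $U\subseteq V$ with a vector $y\in[-2,2]^E$ supported on $\partial U$. A *test of scale $i$ and order $\kappa\ge1$* consists of a threshold $\tau$ and at most $\kappa$ probes, with each vertex in at most $2d$ of the sets $U$. The union of these sets is its *footprint*. Its estimate is
$$\mathrm{est}=\frac1{Kp_i}\sum_{(U,y)}\sum_{v\in U}\sum_{r=1}^K\operatorname{clip}\Big(\sum_{w\notin U}h_{i,v,r}(w)\,y(vw)\Big),$$
where clip truncates to $[-2M,2M]$. Its *noise* is $2^i\theta Z/\lambda$, for a fresh $Z$ with $\Pr[Z\le z]=1/(1+\exp(-z))$. The test *fires* if the estimate plus the noise exceeds $\tau$, and *passes* otherwise. It is *light* if every probe has at most $A2^i$ nonzero entries.

As in [GLL+26], the effect of adaptivity will be a small multiplicative *tilt* that is common to all tests.

**Theorem 2.2.** *Suppose a finite sequence of tests is issued, each a deterministic function of the earlier outcomes. Suppose that, in every run, at most $2^{O(\kappa L)}$ tests have order $\kappa$, and each vertex lies in the footprint of at most $R$ tests that fire. Then with probability at least $1-2^{-3L}$, there are numbers $\zeta(i,v,w)\in[-\alpha,\alpha]$ such that every light test, of scale $i$ and order $\kappa$, satisfies:*

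*(a) Its noise has absolute value at most $\theta\kappa2^i$.*

*(b) Its estimate is within $\theta\kappa2^i$ of $\sum_{(U,y)}\sum_{v\in U,\,w\notin U}(1+\zeta(i,v,w))\,y(vw)$.*

*(c) If $\kappa=1$, at most $9KA$ pairs in the support of its probe are sampled at scale $i$.*

Let $\Pi$ be the sequence of all outcomes, and write $a=(i,v,r)$ for the index of a hash function. We first show that $\Pi$ says little about any one seed.

**Lemma 2.3.** *Let $B_a$ be the event that the conditional law of $h_a$, given $\Pi$ and all other hash functions, does not have density in $[1-\alpha,1+\alpha]$ with respect to its prior. Under the hypotheses of Theorem 2.2, $\Pr[B_a]\le2\exp(-\lambda)$.*

*Proof.* We may assume $i>0$, since otherwise $h_a$ is constant. Fix all hash functions $h$. A test fires with probability $\pi=1/(1+\exp(-f))$, where $f=(\mathrm{est}-\tau)\lambda/(\theta2^{i'})$ and $i'$ is its scale.

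Among tests whose footprint contains $v$, let $\Sigma$ be the sum of the probabilities $\pi$, and let $N\le R$ be the number that fire. Since $1-\pi+\pi\exp(-1)\le\exp(-\pi/2)$, the running value of $\exp(\Sigma/2-N)$ is a supermartingale. Hence $\Pr[\Sigma>4R]\le\exp(-R)$.

Now let $h'$ differ from $h$ only at $a$. This affects only tests of scale $i$ whose footprint contains $v$, and changes their $f$ by at most
$$\beta=\frac{8dM\lambda}{K\theta}\le\frac{8\alpha}{\lambda^3\sqrt R}.$$
For such a test, run under $h$, let $X$ be the logarithm of the ratio between the probabilities of its outcome under $h'$ and under $h$. The derivatives of $\ln\pi$ and $\ln(1-\pi)$ in $f$ are $1-\pi$ and $-\pi$. Thus $|X|\le\beta$ always, and $|X|\le2\beta\pi$ if the test passes.

Conditioned on the past, this gives $\mathbb E X^2\le5\beta^2\pi$. Also $\mathbb E\exp(X)=1$, which gives $|\mathbb EX|\le\mathbb EX^2$. For $s=1/(\beta\sqrt R)\in[1,1/\beta]$, we obtain
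$$\mathbb E\exp(\pm sX)\le1+2s^2\,\mathbb EX^2\le\exp(10\pi/R).$$
So $\exp(\pm s\sum X-10\Sigma/R)$ is a supermartingale, and
$$\Pr\Big[\big|\textstyle\sum X\big|>\alpha/4\text{ and }\Sigma\le4R\Big]\le2\exp(40-s\alpha/4)\le2\exp(40-\lambda^3/32).$$

Take a union bound over the at most $2^{\lambda^2}$ choices of $h'$. Except with probability $2\exp(-\lambda)$, every choice changes the likelihood of $\Pi$ by a factor within $\exp(\pm\alpha/4)$. By Bayes' rule, the density is then within $\exp(\pm\alpha/2)$. ∎

*Proof of Theorem 2.2.* Part (a) follows from $\Pr[|Z|>\lambda\kappa]\le2\exp(-\lambda\kappa)$ and a union bound. At scales $i\le0$, the estimate of a light test is exact, so (b) and (c) hold with $\zeta=0$. We consider $i>0$ from now on.

Order the indices $a$, and let $\chi_a=\Pr[B_a\mid\Pi,h_{<a}]$. There are $2^{O(L)}$ indices. By Lemma 2.3 and Markov's inequality, $\sum_a\chi_a\le1$ except with probability $2^{O(L)}\exp(-\lambda)$.

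Let $\nu_a$ be the law of $h_a$ given $\Pi$, $h_{<a}$ and the complement of $B_a$. If $\chi_a=1$, let it be the prior. Since $B_a$ is determined by $\Pi$ and the other hash functions, $\nu_a$ is a mixture of laws with density in $[1-\alpha,1+\alpha]$. It is within total variation distance $\chi_a$ of the law of $h_a$ given $\Pi,h_{<a}$. Define the tilt by
$$1+\zeta(i,v,w)=\frac1{Kp_i}\sum_{r=1}^K\Pr_{h\sim\nu_{i,v,r}}[h(w)=1].$$

Let $f_a$ be any functions into $[-1,1]$ that are determined by $\Pi$, and let $u\in(0,1]$. Write $\mathbb E_0$ for expectation under the prior. Given $\Pi,h_{<a}$, the variable $f_a(h_a)$ has mean within $2\chi_a$ of $\mathbb E_{\nu_a}f_a$, and second moment at most $2\mathbb E_0|f_a|+\chi_a$. Condition on $\Pi$, reveal the seeds in order, and apply $\exp(z)\le1+z+z^2$ to $z=\pm uf_a(h_a)$. The resulting supermartingales show that, outside an event of probability $2\exp(-\lambda\kappa)$, the inequality $\sum_a\chi_a\le1$ implies
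$$\Big|\sum_af_a(h_a)-\sum_a\mathbb E_{\nu_a}f_a\Big|\le2u\sum_a\mathbb E_0|f_a|+3+\frac{\lambda\kappa}{u}.\tag{1}$$
We also use that a sum $Y$ of $\lambda$-wise independent indicators with mean at most $A$ satisfies
$$\Pr[Y\ge M]\le\frac{A^\lambda/\lambda!}{\binom M\lambda}\le2^{-\lambda}.\tag{2}$$

For (b), let $f_a$ be the sum of the clipped terms that use $h_a$, divided by $4dM$. Lightness gives $\sum_a\mathbb E_0|f_a|\le2KA\kappa/(4dM)$. By (1) with $u=\theta/(16A)$, the estimate differs from its expectation under the laws $\nu_a$ by at most
$$2^i\Big(4uA\kappa+\frac{4dM}K\Big(3+\frac{\lambda\kappa}u\Big)\Big)\le\frac{\theta\kappa2^i}2.$$
By (2), removing the clipping changes that expectation by at most $4\kappa n^22^{i-\lambda}\le\theta\kappa2^i/2$. The unclipped expectation is the sum in (b).

For (c), let $Y_a$ count the $w$ with $y(vw)\ne0$ and $h_a(w)=1$, where $a$ ranges over all indices of scale $i$. Then $\mathbb E_0Y_a\le A$ and $\sum_a\mathbb E_0Y_a\le2KA$. Applying (1) to $\min(Y_a,M)/M$ with $u=1$ gives
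$$\sum_a\min(Y_a,M)\le8KA+M(3+\lambda)\le9KA.$$
Given $\Pi$ and the other hash functions, and outside $B_a$, (2) bounds the probability of $Y_a>M$ by $2^{1-\lambda}$. So the truncation can be dropped.

The failure probabilities above sum to $2^{O(L)-\lambda}\le2^{-3L}$. ∎

## 3 Dense-Sparse Decomposition at a Checkpoint

In this section, we define the reference graphs and bound how much they change.

At time $t$, the algorithm has a *guide* $c=c_t$. This is a known weighted graph with $\frac1{2n}\le c(\partial S)\le4n^2$ for every nonempty proper $S$. It is *valid* if $x_t(\partial S)\le c(\partial S)$ for all $S$. Let $\mathcal C$ be its family from Theorem 1.4, and give $C\in\mathcal C$ the scale $i(C)=\lceil\log_2c(\partial C)\rceil$.

Let $g^\star=\lceil\log_2(4n^3)\rceil$ and $\phi_g=2^g/(4n^2)$. A *checkpoint* stores partitions $\mathcal P_0,\dots,\mathcal P_{g^\star+1}$ of $V$, each refining the previous one. It also stores vertex weights $\mu_g$ for $0\le g\le g^\star$, initially all equal to $\phi_g$. Weights only increase, and the algorithm halts rather than violate the cap
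$$\mu_g(V)\le2n\phi_g.\tag{3}$$

Checkpoint $s\ge1$ is created just after update $s$. It starts with $\mathcal P_g=\{V\}$ for $g\le g^\star$ and with $\mathcal P_{g^\star+1}$ consisting of singletons. Checkpoint $0$ starts with $\mathcal P_0=\{V\}$ and all other partitions consisting of singletons.

**Definition 3.1 (Minority set).** For $S\subseteq V$, the set $U_g(S)$ takes from each $P\in\mathcal P_g$ the set $P\cap S$ if $\mu_g(P\cap S)\le\mu_g(P)/2$, and $P\setminus S$ otherwise.

> **Algorithm 1: Refine**
>
> While some $g\le g^\star$ and $S\subseteq V$ have $\mu_g(U_g(S))>c(\partial S)$:
> split every part of $\mathcal P_g,\dots,\mathcal P_{g^\star}$ along $S$.

Each iteration splits a part, so the loop ends. Afterwards, for all $g$ and $S$,
$$\phi_g|U_g(S)|\le\mu_g(U_g(S))\le c(\partial S).\tag{4}$$
The partition $\mathcal P_0$ is never split, because $\mu_0(V)/2\le1/(4n)$.

The *level* $\operatorname{lev}(e)\in\{0,\dots,g^\star\}$ of a pair is the largest $g$ for which it lies inside a part of $\mathcal P_g$. Levels never increase. We define three kinds of vectors, none of which is stored explicitly:

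- $W_g(e)$ is the value of $x(e)$ at the moment $\mathcal P_g$ first separates $e$, and is $0$ before that moment. Pairs separated at creation take their value at creation.
- $F_g(e)$ is the sum of the updates to $e$ that arrived after creation while $\operatorname{lev}(e)=g$.
- The *reference graph* is $z(e)=W_{\operatorname{lev}(e)+1}(e)$.

Directly from these definitions,
$$F_g(e)=\begin{cases}0&\operatorname{lev}(e)>g,\\x_t(e)-W_{g+1}(e)&\operatorname{lev}(e)=g,\\W_g(e)-W_{g+1}(e)&\operatorname{lev}(e)<g.\end{cases}\tag{5}$$
In particular, $F_g\in\{-1,0,1\}^E$.

We first record the properties of minority sets.

**Lemma 3.2.** *A pair of level $g$ lies in $\partial S$ if and only if it lies in $\partial U_g(S)$. For $U=U_g(S)$,*
$$|F_g|(\partial U)\le x_t(\partial S)+(W_g+W_{g+1})(\partial U).$$
*Each vertex lies in $U_g(C)$ for at most $2d$ sets $C\in\mathcal C$.*

*Proof.* Inside each part, $U_g(S)$ agrees with $S$ or with its complement. This gives the first claim, and (5) then gives the second.

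If $v\in P$ lies in $U_g(C)$, then either $v\in C$, or $C$ holds more than half the weight of $P$. At most $d$ sets are of the first kind. Sets of the second kind intersect pairwise, so by laminarity they form a chain, which has at most $d$ members. ∎

Next, we show that few edges are ever recorded at each level, however long the stream is.

**Lemma 3.3.** *As long as all guides have been valid, $\|W_g\|_1\le10Ln\phi_g$ for $0\le g\le g^\star+1$.*

*Proof.* For $g=g^\star+1$, this follows from $\phi_g\ge n$. For $g\le g^\star$, consider
$$\Phi_g=\sum_{P\in\mathcal P_g}\mu_g(P)\log_2\frac{\mu_g(P)}{\phi_g}\ge0.$$
Initially $\Phi_g\le n\phi_g\log_2n$. By (3), all weight increases together add at most $n\phi_g(\log_2n+3)$. Splitting a part lowers $\Phi_g$ by at least the weight of its lighter side. Thus the iterations of Refine triggered at level $g$ satisfy $\sum\mu_g(U_g(S))\le5Ln\phi_g$.

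Each such iteration adds at most $x_t(\partial S)\le c(\partial S)<\mu_g(U_g(S))$ to $\|W_{g'}\|_1$, for each $g'\ge g$. The claim follows from $\sum_{g\le g'}\phi_g\le2\phi_{g'}$. ∎

## 4 Residual Estimation Algorithm

In this section, we learn the difference between two reference graphs. Superscripts indicate checkpoints.

For an integer $b\ge1$, let $b^-$ be $b$ with its lowest set bit cleared. *Block $b$* has *residual* $D=D^b=z^b-z^{b^-}$. It owns independent samplers $1,\dots,J$, where sampler $j$ has parameters
$$\alpha_j=2^{-j},\qquad R_j=L^3(1+4^{-j}/\gamma).$$
Since $\sqrt{R_j}/\alpha_j=\tilde O(1/\varepsilon)$, every sampler has $K=\tilde O(\varepsilon^{-2})$.

The *type* of a pair $e$ is $\omega=(g,g')=(\operatorname{lev}^{b^-}(e),\operatorname{lev}^b(e))$. Let $E_\omega$ be the set of pairs that currently have type $\omega$. By (5), on $E_\omega$ we have
$$D=W^b_{g'+1}-W^{b^-}_{g+1}=F^{b^-}_g-F^b_{g'}.\tag{6}$$
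The first expression shows that $D(e)$ is fixed while the type of $e$ is fixed. The second involves only updates after time $b^-$.

The *owner* of $\omega$ is level $g$ of checkpoint $b^-$ if $g\ge g'$, and level $g'$ of checkpoint $b$ otherwise. We write $\phi_\omega$, $\mu_\omega$ and $U_\omega$ for the owner's density, weights and minority sets.

**Hypotheses.** For each type, the block keeps a hypothesis at each of the *rungs* $0,\dots,J$.

- Rung $0$ holds $\tilde D_\omega=T^+-T^-$, where all entries of $T^\pm\in\mathbb R_{>0}^E$ start at $\phi_0/n$.
- Rung $j\ge1$ holds numbers $\xi_j(i,v,w)\in[-2\alpha_j,2\alpha_j]$, initially zero. Their purpose is to cancel the tilt of sampler $j$.

**Size tests.** These keep the samples small enough to recover. Let $s\in\{b^-,b\}$, $g\le g^\star$, $C\in\mathcal C$ and $U=U_g^s(C)$. The size test at scale $i\ge i(C)$ has order $1$, probe $(U,|F^s_g|\mathbf 1_{\partial U})$ and threshold $2\Lambda2^i$. It is run on each sampler.

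**Cut tests.** Fix a type $\omega$, a sign $\sigma\in\{\pm1\}$ and a nonempty $\mathcal F=\{C_1,\dots,C_\kappa\}\subseteq\mathcal C$, listed by nonincreasing scale. Let $i=i(C_\kappa)$, and let $l_0$ be the number of members of scale greater than $i$. Set $k=\sum_{l=1}^\kappa2^{i(C_l)}\ge\kappa2^i$ and $S_l=C_1\triangle\cdots\triangle C_l$. For $l>l_0$, define
$$U_l=U_\omega(C_l),\qquad q_l=\sigma\mathbf 1_{E_\omega}(\mathbf 1_{\partial S_l}-\mathbf 1_{\partial S_{l-1}}).$$
The vector $q_l$ is supported on $E_\omega\cap\partial C_l\subseteq\partial U_l$. Define also
$$q=\sum_{l>l_0}q_l=\sigma\mathbf 1_{E_\omega}(\mathbf 1_{\partial S_\kappa}-\mathbf 1_{\partial S_{l_0}}),\qquad\vec q(i,v,w)=\sum_{l>l_0:\ v\in U_l}q_l(vw),$$
with $\vec q=0$ at other scales. We have $|q|\le1$, and $|\vec q|\le2d$ by Lemma 3.2.

Let $\mathrm{val}_0=\langle q,\tilde D_\omega\rangle$. For $j\ge1$, let $\mathrm{val}_j$ be the estimate of sampler $j$ at scale $i$ for the probes $(U_l,y_l)$, $l>l_0$, where
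$$y_l(vw)=q_l(vw)\big(D(vw)+|D(vw)|\,\xi_j(i,v,w)\big)\qquad(v\in U_l,\ w\notin U_l).$$
The *cut test at rung $j\in[J]$* fires if $\mathrm{val}_j-\mathrm{val}_{j-1}$, plus noise of scale $i$, exceeds $4\theta k$. For sampler $j$, this is a test of order $\kappa$ with threshold $4\theta k+\mathrm{val}_{j-1}$. If $j\ge2$, it is also a test of order $\kappa$ for sampler $j-1$, with negated probes and threshold $4\theta k-\mathrm{val}_j$.

A *step of size $\eta'$* at rung $0$ replaces $T^\pm$ by $T^\pm(1\pm\eta'q)$, which is the Prod update of [CMS07]. At rung $j\ge1$, it adds $\eta'\vec q$ to $\xi_j$ and truncates the entries to $[-2\alpha_j,2\alpha_j]$.

We call a test that fires an *alarm*. Tests with empty footprint are skipped, since all their vectors are zero.

> **Algorithm 2: Sweep($b$)**
>
> 1. For each sampler and each $s,g,C$, run the size tests from the largest scale down to $i(C)$. On an alarm, double $\mu^s_g$ on $U^s_g(C)$ and return.
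> 2. Run the cut test for each $\omega,\mathcal F,\sigma$ and $j\in[J]$. On an alarm:
>    - take a step of size $\eta$ at rung $j-1$ and a step of size $-\eta/4$ at rung $j$;
>    - multiply $\mu_\omega$ by $1+4^j\gamma$ on the footprint, and return.

Sweep will only be called when (4) holds. Fix a tilt $\zeta_j$ for each sampler. We call an initial part of the run *good* if its guides are valid and its tests are light and satisfy (a)–(c) of Theorem 2.2 with these tilts.

We first show that the size tests guarantee lightness.

**Lemma 4.1.** *In a good part of the run, each size alarm has $(W_g^s+W^s_{g+1})(\partial U)\ge\Lambda\mu^s_g(U)$. The test that follows a good part is light.*

*Proof.* Let $N=|F_g^s|(\partial U)$. The estimate plus the noise lies in $[N/2-2^i,\,3N/2+2^i]$. An alarm therefore implies $N>(\Lambda+1)2^i$. Both $x_t(\partial C)$ and $\mu_g^s(U)$ are at most $c(\partial C)\le2^i$, so Lemma 3.2 gives the first claim.

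A size test that passes has $N\le5\Lambda2^i$, so the test at scale $i-1$ is light. The test at the largest scale is always light. When the cut tests begin, all size tests of the sweep have passed. By (6) and Lemma 3.2,
$$\|q_lD\|_1\le|F_g^{b^-}|\big(\partial U_g^{b^-}(C_l)\big)+|F_{g'}^b|\big(\partial U_{g'}^b(C_l)\big)\le A2^i.\tag{7}$$
Thus the cut tests are light. ∎

We now bound the mistakes of the learner.

**Lemma 4.2.** *Fix a block and a type $\omega$. In a good part of the run, their cut alarms satisfy $\sum4^jk\le\Gamma n\phi_\omega$. If, within one sweep, the tests for $\mathcal F$ pass at all rungs with both signs, then $|\langle q,\tilde D_\omega-D\rangle|\le(7J+6)\theta k$.*

*Proof.* Let $D^*=W_{g'+1}^b-W_{g+1}^{b^-}\in\{-1,0,1\}^E$, evaluated at the end of the good part. By (6), at every earlier test $D$ agreed with $D^*$ on the set $E_\omega$ of that moment. Lemma 3.3 gives $\|D^*\|_1\le40Ln\phi_\omega$. For $j\ge1$, define
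$$\xi_j^*(i,v,w)=D^*(vw)\Big(\frac1{1+\zeta_j(i,v,w)}-1\Big)\in[-2\alpha_j,2\alpha_j].$$
Let $\langle\cdot,\cdot\rangle_j$ be the inner product that gives coordinate $(i,v,w)$ the weight $|D^*(vw)|(1+\zeta_j(i,v,w))$, and let $\|\cdot\|_{(j)}$ be its seminorm.

For a cut test, put
$$\mathrm{err}_0=\langle q,\tilde D_\omega-D\rangle,\qquad\mathrm{err}_j=\langle\vec q,\xi_j-\xi_j^*\rangle_j.$$
We have $(1+\zeta_j)(D^*+|D^*|\xi_j^*)=D^*$. Hence part (b) of Theorem 2.2 says that $\mathrm{val}_j$ is within $\theta k$ of $\langle q,D\rangle+\mathrm{err}_j$. For $j=0$ these are equal. It follows that $\mathrm{err}_j-\mathrm{err}_{j-1}\ge\theta k$ if the test at rung $j$ fires, and $\mathrm{err}_j-\mathrm{err}_{j-1}\le7\theta k$ if it passes.

By (7), $\sum_{v,w}|\vec q(i,v,w)D(vw)|\le Ak$. Therefore
$$|\mathrm{err}_J|\le\tfrac32\cdot4\alpha_J\cdot Ak\le6\theta k,\qquad\|\vec q\|_{(j)}^2\le3dAk.$$
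Changing the sign $\sigma$ negates every $\mathrm{err}_j$. Summing over the rungs thus proves the second claim.

For the first claim, we use the nonnegative potentials
$$\Psi_0=\sum_e\big(T^+(e)+T^-(e)\big)-\sum_{D^*(e)=1}\ln T^+(e)-\sum_{D^*(e)=-1}\ln T^-(e),\qquad\Psi_j=\frac{4^j}2\|\xi_j-\xi_j^*\|_{(j)}^2.$$
There are $O(L)$ scales, so each potential starts at most at $n\phi_0+O(L)\|D^*\|_1$. Their sum starts at $O(L^3n\phi_\omega)$.

A step of size $\eta'$ at rung $j$, with $|\eta'|\le1/2$, increases $\Psi_j$ by at most
$$4^j\big(\eta'\,\mathrm{err}_j+\tfrac32\eta'^2dAk\big).$$
For $j=0$, this follows from $\ln(1+u)\ge u-u^2$ and $\|qD\|_1\le Ak$. For $j\ge1$, expand the square and note that truncation moves no entry away from $\xi_j^*$.

An alarm at rung $j$ therefore changes the sum of the potentials by at most
$$4^{j-1}\big(\eta(\mathrm{err}_{j-1}-\mathrm{err}_j)+2\eta^2dAk\big)\le-4^j\eta\theta k/8.$$
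Hence $\sum4^jk=O(L^3n\phi_\omega/(\eta\theta))\le\Gamma n\phi_\omega$. ∎

Finally, we show that the weights can pay for all alarms.

**Lemma 4.3.** *No alarm in a good part of the run would violate (3).*

*Proof.* Fix a checkpoint and a level $g$. We bound the total increase of $\mu_g(V)$, including the alarm in question.

Since (3) held before this alarm, each vertex lies in at most $\log_2(2n)+1\le3L$ of the sets $U$ that are doubled. Each pair thus lies in at most $6L$ of their boundaries. The entries of $W_g$ and $W_{g+1}$ never decrease, so Lemmas 4.1 and 3.3 give
$$\Lambda\sum\mu_g(U)\le6L\,\|W_g+W_{g+1}\|_1\le180L^2n\phi_g.$$
Size alarms therefore add at most $n\phi_g/2$.

By (4), the footprint of a cut alarm has weight at most $k$, so the alarm adds at most $4^j\gamma k$. The checkpoint is an endpoint of $O(L)$ blocks, and in each of them level $g$ owns $O(L)$ types. By Lemma 4.2, cut alarms add $O(L^2\gamma\Gamma n\phi_g)\le n\phi_g/2$. ∎

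## 5 Adversarially Robust Cut Sparsification

In this section, we assemble the residuals and prove Theorem 1.2.

Let $\operatorname{ch}(t)$ be the set of positive terms of $t,t^-,(t^-)^-,\dots$. We always have $z^0=0$. During round $t$ we have $z^t=x_t$, because checkpoint $t$ has recorded values only at time $t$. Hence
$$x_t=\sum_{b\in\operatorname{ch}(t)}D^b.\tag{8}$$

Block $b$ is *open* at the times in $[b^-,2b-b^-)$, and belongs to $\operatorname{ch}(t)$ exactly for $t\in[b,2b-b^-)$. Blocks with the same lowest set bit have disjoint intervals, so at most $L+1$ blocks are open at once. While $b$ is open, $b^-\in\operatorname{ch}(t)\cup\{0\}$.

A *candidate* is a weighted graph with $O(n/\varepsilon^2)$ edges and total weight at most $n^2$, whose weights are multiples of $\varepsilon/(100n^2)$. The edge bound is that of Theorem 1.3 at accuracy $\varepsilon/10$.

> **Algorithm 3: Adversarially robust cut sparsification**
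>
> Set $H_0=0$. Create checkpoint $0$ and the samplers of the blocks with $b^-=0$. For $t=1,\dots,m$:
>
> 1. Receive the update to $e_t$. Create checkpoint $t$ and the samplers of the blocks with $b^-=t$. Discard blocks that are no longer open and checkpoints outside $\operatorname{ch}(t)\cup\{0\}$.
> 2. Set the guide $c_t=2H_{t-1}+\mathbf 1_{e_t}+n^{-2}\mathbf 1_E$, and find its family $\mathcal C$.
> 3. Run Refine on all checkpoints. Then run Sweep($b$) for each $b\in\operatorname{ch}(t)$. After any alarm, restart this step.
> 4. Let $\hat x=\sum_{b\in\operatorname{ch}(t)}\sum_\omega\mathbf 1_{E^b_\omega}\tilde D^b_\omega$. Let $f(S)=\hat x(\partial S)$ if this is at least $1/2$, and $f(S)=0$ otherwise.
> 5. Output the first candidate $H_t$ with $|H_t(\partial S)-f(S)|\le\frac\varepsilon2f(S)$ for all $S$. Halt if there is none.

Since $H_{t-1}$ is a candidate, $c_t$ always satisfies the bounds required of a guide.

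We first analyze an *ideal run*, in which the tests are evaluated with direct access to the vectors $F_g^s$.

**Lemma 5.1.** *With probability at least $1-\delta/2$, the conclusion of Theorem 2.2 holds for every sampler in the ideal run.*

*Proof.* Consider sampler $j$ of block $b$. Fix the adversary's coins, all other samplers, and a separate tape of noise for the tests that do not involve this sampler. The sampler then influences the run only through the outcomes of its tests. So each of its tests is a deterministic function of its earlier outcomes.

Unless it halts the run, an alarm involving this sampler multiplies a weight $\mu_g^s(v)$ by at least $\min(2,1+4^j\gamma)$, for each $v$ in its footprint. Here $s\in\{b^-,b\}$, so there are $O(L)$ such weights per vertex. By (3), each grows by a factor of at most $2n$. A vertex is therefore in at most $O(L^2(1+4^{-j}/\gamma))\le R_j$ of these alarms.

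Every alarm has a nonempty footprint, so the same argument bounds the number of alarms in the whole run by $2^{O(L)}$. Thus there are $2^{O(L)}$ sweeps. Each has at most $L^{O(1)}(2n)^\kappa$ tests of order $\kappa$.

These bounds hold in every run, good or not. Theorem 2.2 applies, and a union bound over the $mJ$ samplers finishes the proof. ∎

We now prove correctness.

**Lemma 5.2.** *On the event of Lemma 5.1, the ideal run is good throughout and never halts early, and every $H_t$ is an $\varepsilon$-sparsifier of $x_t$.*

*Proof.* Fix the tilts given by that event, and argue by induction along the run. Suppose that the run is good through round $t-1$ and that $H_{t-1}$ is correct. Since $\varepsilon\le1/2$, for every $S$,
$$x_t(\partial S)\le c_t(\partial S)\le3x_t(\partial S)+5.$$
So the new guide is valid. By Lemma 4.1, each successive test is light, and hence satisfies (a)–(c). The run thus stays good. By Lemma 4.3 it does not halt in Step 3. There are finitely many alarms, so Step 3 ends with a pass in which no test fires.

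Fix $S$ and take $\mathcal F$ from Theorem 1.4. For each scale $i$ occurring in $\mathcal F$, consider the subfamily of members of scale at least $i$. It has $k\le2\rho\,c_t(\partial S)$. For a fixed block and type, the vectors $q$ of these subfamilies, with $\sigma=1$, telescope to $\mathbf 1_{E_\omega}\mathbf 1_{\partial S}$.

We apply Lemma 4.2 to each of the $O(L)$ blocks, $O(L^2)$ types and $O(L)$ scales. Skipped tests have $q=0$. By (8),
$$|\hat x(\partial S)-x_t(\partial S)|\le O(L^4J\rho\theta)\,c_t(\partial S)\le\frac\varepsilon{100}\big(3x_t(\partial S)+5\big).$$
If $x_t(\partial S)=0$, this gives $f(S)=0$. Otherwise $x_t(\partial S)\ge1$, and $f(S)$ is within a factor $1\pm\varepsilon/10$ of $x_t(\partial S)$.

Take a subgraph $(\varepsilon/10)$-sparsifier from Theorem 1.3 and round its weights down to the allowed multiples. Empty cuts stay empty, and the others change by at most $\varepsilon/100$. The result is a candidate that passes Step 5. Conversely, every candidate that passes Step 5 is an $\varepsilon$-sparsifier of $x_t$. ∎

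It remains to carry out the ideal run in small space.

**Lemma 5.3.** *Given the same hash functions and noise, a streaming algorithm with $\tilde O(n/\varepsilon^2)$ bits reproduces every good ideal run.*

*Proof.* There are $O(L)$ checkpoints and open blocks at any time. We account for each component.

*Tests.* For each open block, sampler, scale $i$, existing checkpoint $s\in\{b^-,b\}$ and level $g$, we keep the sketch of Lemma 1.5 with $N=9KA$. It is applied to $F_g^s$ restricted to the pairs sampled at scale $i$. The samplers exist from time $b^-$, before any update enters these vectors. So the sketches can be maintained by sending each update to the current level of its pair. The sketches and seeds take $\tilde O(nK)=\tilde O(n/\varepsilon^2)$ bits.

By (c), the sampled entries needed for each size test are recovered exactly. A cut test needs $D$ only on sampled pairs of $E_\omega\cap\partial C_l$. By (6) and Lemma 3.2, these values are obtained by repeating the recoveries of the size tests for $C_l$ at scale $i(C_l)$.

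*Checkpoints.* We store each partition as its tree of splits, with a time stamp on every split. This takes $\tilde O(n)$ bits and determines $E_\omega$ at every earlier moment. Each weight is stored through $J+1$ counters, one for each possible multiplier.

*Hypotheses.* For each cut alarm, we store its scale, rung, sign and time stamp, the set $U_\omega(S_{l_0})$, and the nonempty sets $U_l$ in order. By Lemma 3.2, these determine every $q_l$, and hence $q$ and $\vec q$. By (4) and the subadditivity of cuts under $\triangle$, the sets have total size at most $k/\phi_\omega$. At least one is nonempty, so the record takes $O(Lk/\phi_\omega)$ bits. By Lemma 4.2, the records of one block and type take $O(L\Gamma n)=\tilde O(n/\varepsilon^2)$ bits.

Any entry of $T^\pm$ or $\xi_j$ is computed on demand by replaying the at most $\Gamma n$ records. Exact arithmetic over a common denominator needs $\tilde O(n/\varepsilon^2)$ bits.

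*Searches.* All remaining operations enumerate vertex sets, laminar families, their subfamilies, or candidates, one at a time. Each of these takes $\tilde O(n/\varepsilon^2)$ bits. ∎

Combining correctness with the space bound gives our main result.

*Proof of Theorem 1.2.* Run the implementation of Lemma 5.3, halting if it would exceed its space bound. By Lemmas 5.1–5.3, all outputs are correct with probability at least $1-\delta/2$.

The noise serves only to flip one coin of known bias for each test. Since $|\mathcal C|\le2n$, there are $2^{O(n+L)}$ tests. Computing each bias to $O(n+L)$ bits therefore changes the law of the run by at most $\delta/2$ in total variation, and fits within the space bound. ∎
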